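\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,times}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{subsection}
\numberwithin{thm}{subsection}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bdry}{\partial}
\newcommand{\op}{\operatorname}
\newcommand{\wt}{\widetilde}
\newcommand{\FA}{\mathfrak{A}}
\newcommand{\step}[1]{\vskip.1in\noindent{\em #1}}

\begin{document}

\title[Cylindrical contact homology and universal tightness]
{Cylindrical contact homology of universally tight contact three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


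\begin{abstract}
For any nondegenerate contact form on a closed $3$-manifold, the rigid holomorphic planes and cylinders can be counted with a generic almost complex structure. We prove that, whenever the signed count of planes vanishes, the cylinders define a homology which depends only on the contact structure. This invariant extends to every universally tight contact structure. In particular, universally tight contact $3$-manifolds have nonzero contact homology.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper removes the hypertightness assumption from the theory of cylindrical contact homology in dimension three. Throughout, $(M,\xi)$ is a closed connected cooriented contact $3$-manifold with universal cover $\wt M$. It is {\em universally tight} if the pullback of $\xi$ to $\wt M$ is tight.

Let $\alpha$ be a nondegenerate contact form for $\xi$, let $J$ be an adapted almost complex structure on $\R\times M$, and let $CC(\alpha)$ be the $\Q$-vector space generated by the good Reeb orbits. For a good orbit $\gamma$ consider the signed counts of cylinders and planes
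\begin{equation}\label{eqn: counts}
\bdry\gamma=\sum_{\gamma'\text{ good}}\frac{\#(\mathcal{M}^{\op{ind}=1}_J(\gamma,\gamma')/\R)}{m(\gamma')}\,\gamma',
\qquad n(\gamma)=\#(\mathcal{M}^{\op{ind}=1}_J(\gamma,\varnothing)/\R).
\end{equation}
Here the curves carry asymptotic markers and $m(\gamma')$ is the covering multiplicity. We call $(\alpha,J)$ {\em unobstructed} if $J$ is generic and $n(\gamma)=0$ for all good $\gamma$. For generic $J$ this holds, for instance, when no orbit has Conley-Zehnder index $2$ with respect to a bounding disk.

\begin{thm}\label{thm: main}
Let $(M,\xi)$ be a closed connected contact $3$-manifold.
\begin{enumerate}
\item For every nondegenerate $\alpha$ and generic $J$, the moduli spaces in \eqref{eqn: counts} are finite and transversely cut out. If $(\alpha,J)$ is unobstructed, then $\bdry^2=0$ and $\xi$ is universally tight.
\item Suppose $\xi$ is universally tight. Then the contact homology algebra of every nondegenerate $\alpha$ has an augmentation supported on the contractible orbits of degree zero. Up to isomorphism, the linearized homology $HC(M,\xi)$ at such an augmentation depends only on $(M,\xi)$. For every unobstructed pair,
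$$H(CC(\alpha),\bdry)\simeq HC(M,\xi).$$
\item If moreover $M$ is aspherical, then the summand of $HC(M,\xi)$ generated by contractible orbits is zero, and the homologies for any two sets of choices $\mathcal{D}_1,\mathcal{D}_2$ are related by a canonical isomorphism $\Phi_{\mathcal{D}_2\mathcal{D}_1}$, with $\Phi_{\mathcal{D}_3\mathcal{D}_2}\circ\Phi_{\mathcal{D}_2\mathcal{D}_1}=\Phi_{\mathcal{D}_3\mathcal{D}_1}$.
\end{enumerate}
All the isomorphisms respect the $\Z/2$-grading and the free homotopy classes of orbits.
\end{thm}

The invariance comes from a structural result. Let $A(\alpha)$ be the quotient of the contact homology algebra by the ideal generated by the noncontractible orbits. When $\xi$ is universally tight it is $\Z$-graded, the degree of an orbit being its Conley-Zehnder index minus one.

\begin{thm}\label{thm: contractible}
Let $\alpha$ be a nondegenerate contact form for $(M,\xi)$.
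\begin{enumerate}
\item If $\xi$ is not universally tight, then $H(A(\alpha))=0$.
\item If $\xi$ is universally tight, then $H_0(A(\alpha))=\Q$ and $H_k(A(\alpha))=0$ for $k<0$.
\item If $\xi$ is universally tight and $M$ is aspherical, then $H(A(\alpha))=\Q$.
\end{enumerate}
\end{thm}

By (1), the augmentations in Theorem~\ref{thm: main}(2) exist {\em only} for universally tight $\xi$, so the range of that statement is optimal. By (3), the algebra $A(\alpha)$ of a universally tight structure on an aspherical manifold has the same homology as that of a hypertight one. Since $A(\alpha)$ is a unital quotient of the full algebra, we also obtain:

\begin{cor}
A universally tight closed contact $3$-manifold has nonzero contact homology.
\end{cor}

Tightness alone does not suffice, by examples of Avdek~\cite{Av} and Li-Zhou~\cite{LZ}. It follows that all such examples are virtually overtwisted.

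Cylindrical contact homology goes back to Eliashberg-Givental-Hofer~\cite{EGH}. Bao-Honda~\cite[Theorem 1.0.1]{BH1} constructed it and proved its invariance for hypertight contact $3$-manifolds. These manifolds are aspherical by Hofer~\cite{Ho}, so they fall under Theorem~\ref{thm: main}(3). Invariance for hypertight forms was also obtained by Pardon~\cite{Pa} and Hutchings-Nelson~\cite{HN2}.

For forms with contractible orbits, Hutchings-Nelson~\cite{HN1} proved $\bdry^2=0$ in the dynamically convex case, under an embeddedness hypothesis which according to \cite{HN2} can be dropped, and announced invariance. In \cite[Remark 1.4(c)]{HN1} they predicted that $\bdry^2=0$ still holds when all contractible orbits have index $\geq2$ and the counts of planes vanish. De Oliveira-Salom\~ao~\cite{OS} recently proved this when the contractible orbits of index $2$ and $3$ are embedded and the planes occur in opposite pairs. Theorem~\ref{thm: main} confirms the prediction with no lower bound on the indices, and adds invariance.

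Full contact homology was constructed in \cite{Pa,BH2}, and Chaidez~\cite{Ch} showed that its linearization depends only on the weak equivalence class of the augmentation. This settles invariance of the virtual counts when there are no contractible orbits of degree zero. In general a cobordism between two unobstructed pairs may contain rigid planes, which change the augmentation. Theorem~\ref{thm: contractible} is what controls them.

\begin{rmk}
The complex $(CC(\alpha),\bdry)$ involves no abstract perturbations. In contrast with \cite{BH1,HN1,OS}, however, our proofs use them, through the properties of Pardon's counts listed in Theorem~\ref{thm: Pardon}. When $M$ is not aspherical we do not prove that the isomorphisms are canonical. We also do not claim that every universally tight $\xi$ has an unobstructed pair. Finally, $\Q$ cannot be replaced by $\Z$, by Chanda~\cite{Cha}.
\end{rmk}

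\begin{proof}[Outline of proof.]
In Section~\ref{section: differential} we use winding numbers to show that planes and cylinders of index one never break and are always regular. Thus $n$ and $\bdry$ are the constant and linear terms of the full differential.

To prove Theorem~\ref{thm: contractible} we pass to $\wt M$. Compatibility with coverings is not among the stated properties of the virtual counts. We therefore eliminate the elliptic orbits up to a large action, as in \cite{BH1}, and show in Section~\ref{section: hyperbolic} that the full differential is then an ordinary count, which lifts.

Curves of bounded action have bounded diameter in $\wt M$ (Section~\ref{section: confinement}). Given a cycle in $\wt M$, we enclose it in a large holed $3$-sphere and enlarge the contact form near the boundary until the relevant curves cannot escape. This does not disturb the cycle. We then shrink the form in the interior to a model whose orbits have positive degree (Section~\ref{section: model}). It follows that a cycle of degree $\leq 0$ is homologous to a constant, with uniform bounds on the primitive (Section~\ref{section: cover}). In Section~\ref{section: definition} we assemble these primitives into an equivariant homotopy, which descends to $M$.
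\end{proof}

\section{Almost complex structures and moduli spaces}

\subsection{Contact forms}

An {\em orbit} is a closed Reeb orbit, possibly multiply covered, and its {\em action} is $\mathcal{A}(\gamma)=\int_\gamma\alpha$. We write $\alpha\leq\alpha'$ if $\alpha'=f\alpha$ with $f\geq1$. A form is {\em $L$-hyperbolic} if it is nondegenerate and its orbits of action $\leq L$ are hyperbolic. We use the standard genericity of nondegenerate forms in its relative version.

\begin{fact}\label{fact: generic}
Let $O$ be an open subset of a closed contact manifold, and suppose that all the orbits of $\alpha$ disjoint from $O$ are nondegenerate. Then $f\alpha$ is nondegenerate for some $f\geq1$ which is arbitrarily $C^\infty$-close to $1$ and equal to $1$ outside $O$.
\end{fact}

The next result is due to Colin-Ghiggini-Honda~\cite[Theorem 2.5.2]{CGH}; see also \cite[Section 2]{BH1}. Its last sentence records that their construction takes place in small neighborhoods of the elliptic orbits.

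\begin{thm}[Elimination of elliptic orbits]\label{thm: elimination}
Let $\alpha$ be nondegenerate and $L>0$. There are functions $f$, arbitrarily $C^1$-close to $1$, such that all the orbits of $f\alpha$ of action $<L$ are hyperbolic. One can take $f=1$ outside a given neighborhood of the elliptic orbits of $\alpha$ of action $\leq L$.
\end{thm}

\begin{cor}\label{cor: elimination}
Let $\alpha$ be $L_0$-hyperbolic, with $n_0$ orbits of action $\leq L_0$. For all $L,\eta>0$ there is an $L$-hyperbolic form $f\alpha$ with $|f-1|_{C^1}<\eta$ which has at most $n_0$ orbits of action $<L_0$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm: elimination} with the bound $L+1$ and with $f=1$ on a fixed neighborhood of the $n_0$ orbits. As $f\to1$ in $C^1$, the Reeb vector fields converge in $C^0$. By the Arzel\`a-Ascoli theorem, the orbits of $f\alpha$ of action $\leq L_0$ eventually lie in that neighborhood, and hence are orbits of $\alpha$. Now make the form nondegenerate by a $C^\infty$-small perturbation.
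\end{proof}

\subsection{Monotone paths}

Let $(Y,\xi)$ be a contact $3$-manifold. A {\em monotone path} is a family $(\alpha_s,j_s)_{s\in\R}$, independent of $s$ for $s\gg0$ and for $s\ll0$, where $\alpha_s=f_s\alpha$ is a contact form with $\bdry_sf_s\geq0$ and $j_s$ is a positively oriented complex structure on $\xi$. It goes {\em from} its value at $+\infty$ {\em to} its value at $-\infty$, and these two forms are assumed nondegenerate. Define $J$ on $\R\times Y$ by $J\bdry_s=R_{\alpha_s}$ and $J|_\xi=j_s$. Then $(\R\times Y,e^s\alpha_s)$ is an exact cobordism which tames $J$. A constant path gives the symplectization with an adapted $J$. In that case $j$, or $J$, is {\em generic} if all simple curves are regular; this is a residual condition by \cite{Dr}.

A {\em curve} is a connected finite energy $J$-holomorphic curve $u$ of genus zero with one positive end $\gamma_0$ and $k\geq0$ negative ends $\gamma_1,\dots,\gamma_k$. If $\mu_i$ is the Conley-Zehnder index of $\gamma_i$ in a trivialization of $u^*\xi$, then
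$$\op{ind}(u)=k-1+\mu_0-\mu_1-\dots-\mu_k.$$
The $2$-forms $e=u^*d_Y\alpha_s$ and $v=u^*(ds\wedge\alpha_s)$ are nonnegative, and $e+v$ is the area form of $u$. Viewing $\alpha_s$ as a $1$-form $\lambda$ on $\R\times Y$, we have $u^*d\lambda=e+(\bdry_s\log f_s)v$. Apply Stokes' theorem to $\lambda$ and to $(\int_{-\infty}^s\phi)\lambda$, where $\phi\geq0$ has compact support. This gives
\begin{equation}\label{eqn: energy}
\int e\leq E(u):=\mathcal{A}(\gamma_0)-\sum_{i\geq1}\mathcal{A}(\gamma_i),
\qquad \int\phi(s)\,v\leq\mathcal{A}(\gamma_0)\int_\R\phi.
\end{equation}
In a symplectization, $E(u)=0$ exactly when $u$ covers a trivial cylinder.

A {\em tree} is a finite rooted tree of curves, each for its own monotone path on $Y$, in which the positive ends of the children of a curve are matched with distinct negative ends of that curve. Its {\em top} is the positive end of the root, and its {\em action} is the action of the top. The sum of the energies $E(u)$ is at most the action. The {\em trace} of a tree is the closure of the union of the projections of its curves to $Y$. It is compact and connected.

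\subsection{The contact homology algebra}

Suppose $Y$ is closed and $\alpha$ is nondegenerate. Let $\FA(\alpha)$ be the free unital supercommutative $\Q$-algebra on the orientation lines of the good orbits. An element has {\em action $<L$} if the total action of each of its monomials is $<L$. We use \cite[Theorem 1.1]{Pa} in the following form.

\begin{thm}[Pardon]\label{thm: Pardon}
There are virtual counts, depending on perturbation data, with these properties.
\begin{enumerate}
\item[(P1)] The counts of index one curves modulo $\R$ in the symplectization define a derivation $d$ of $\FA(\alpha)$ with $d^2=0$. For a monotone path from $\alpha_+$ to $\alpha_-$ and any perturbation data at its ends, the counts of index zero curves define a map $\Phi:\FA(\alpha_+)\to\FA(\alpha_-)$ of unital differential algebras.
\item[(P2)] The moduli spaces are compactified by trees, in which trivial cylinders in symplectizations are omitted. A count is zero if the compactified space is empty. If that space is regular, the coefficient is the ordinary signed number of curves with an asymptotic marker at the positive end.
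\item[(P3)] Deforming a path, or changing its perturbation data while fixing those at the ends, changes $\Phi$ by a chain homotopy. The map of a concatenation is chain homotopic to the composition. The homotopies count finite collections of curves for the intermediate paths, and a coefficient vanishes if its compactified moduli space is empty.
\item[(P4)] Perturbation data and counts are natural under isomorphisms of $(Y,\alpha,j)$.
\end{enumerate}
\end{thm}

Let $I\subset\FA(\alpha)$ be the ideal generated by the noncontractible orbits. A curve whose positive end is noncontractible has a noncontractible negative end. Hence $d$, $\Phi$ and the homotopies preserve $I$ and $I^2$, and by \eqref{eqn: energy} none of them increases action. We obtain a differential algebra and a differential module over it (cf.\ \cite[Section 1.8]{Pa}):
$$A(\alpha)=\FA(\alpha)/I,\qquad P(\alpha)=I/I^2.$$
Every orbit that occurs in $d\gamma$ has smaller action than $\gamma$.

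The next lemma is the argument of \cite[Lemma 1.2]{Pa}, with the filtrations recorded.

\begin{lemma}\label{lemma: continuation}
Let $\alpha_2\leq\alpha_1\leq D\alpha_2$, and let $\Phi$ be the map of a monotone path from $\alpha_1$ to $\alpha_2$.
\begin{enumerate}
\item $\Phi$ induces isomorphisms on $H(A)$ and $H(P)$, which are independent of the path and compatible with composition.
\item If $x\in A(\alpha_1)$ is a cycle of action $<L$ and $\Phi(x)=c\in\Q$, then $x=c+dw$ with $w$ of action $<DL$.
\end{enumerate}
\end{lemma}

\begin{proof}
Monotone paths with given ends form a connected space, so independence and compatibility follow from (P3). The composition of $\Phi$ with a map from $\alpha_2$ to $\alpha_1/D$ is homotopic to the map $\Psi$ of a path of constant multiples of $\alpha_1$ with fixed $j$. For this path $J$ becomes $\R$-invariant after reparametrizing $s$. Trivial cylinders are regular, so
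\begin{equation}\label{eqn: triangular}
\Psi(\gamma)=\gamma+(\text{a polynomial in orbits of smaller action}),
\end{equation}
and $\Psi$ does not increase $\alpha_1$-action. Thus $\Psi$ is invertible, $\Psi(I)=I$, and $\Psi^{-1}$ does not increase $\alpha_1$-action. Applying the same reasoning to $D\alpha_2\geq\alpha_1\geq\alpha_2$ gives (1). In (2), the homotopy gives $\Psi(x)-c=dy$, where $y$ has action $<L$ for $\alpha_1/D$. Take $w=\Psi^{-1}(y)$.
\end{proof}

On the standard $S^3$, the form of an irrational ellipsoid has only orbits of degree $\geq2$. Mapping to a small multiple of this form shows that $A(\alpha)$ has an augmentation for every nondegenerate $\alpha$ on the standard $S^3$.

\section{Automatic transversality and the differential}\label{section: differential}

In this section $\alpha$ is any nondegenerate form on $M$, $J$ is generic, and all curves lie in the symplectization.

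\subsection{Winding numbers}

Let $\theta_i$ be the rotation number of the end $\gamma_i$ of $u$ in a trivialization of $u^*\xi$, so that $\mu_i=\lfloor\theta_i\rfloor+\lceil\theta_i\rceil$. The end is {\em even} if $\theta_i\in\Z$ and {\em odd} otherwise. Rotation numbers are multiplicative under covers, so a cover of a trivial cylinder satisfies $\theta_0=\theta_1+\dots+\theta_k$.

Suppose $E(u)>0$. By Hofer-Wysocki-Zehnder~\cite{HWZ}, the asymptotic winding numbers satisfy $w_0\leq\lfloor\theta_0\rfloor$ and $w_i\geq\lceil\theta_i\rceil$ for $i\geq1$. Moreover, the $\xi$-component of $du$ has $w_0-\sum_{i\geq1}w_i+k-1$ zeros, all of positive multiplicity. Therefore
\begin{equation}\label{eqn: c}
c(u):=\lfloor\theta_0\rfloor-1-\sum_{i\geq1}(\lceil\theta_i\rceil-1)\geq0.
\end{equation}
If $\#\Gamma_0(u)$ is the number of even ends, then $2c(u)=\op{ind}(u)-2+\#\Gamma_0(u)$.

\begin{lemma}\label{lemma: c zero}
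Suppose $E(u)>0$ and $c(u)=0$. Then $u$ is immersed, and:
\begin{enumerate}
\item if the positive end is even, then no negative end is even;
\item if $k\geq1$ and all the negative ends are even, then $k=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
All the winding bounds are equalities and the $\xi$-component of $du$ has no zeros. Hence $u$ is an unbranched cover of an immersed simple curve $\bar u$. Suppose an end of $u$ covers an end of $\bar u$ with degree $q$, so that $w=q\bar w$ and $\theta=q\bar\theta$. Since $|w-\theta|<1$, we have $|\bar w-\bar\theta|<1$. Thus the winding bounds of $\bar u$ are equalities and $c(\bar u)=0$. If the end of $u$ is even, then $w=\theta$, so $\bar w=\bar\theta$ and the end of $\bar u$ is even.

By genericity $1\leq\op{ind}(\bar u)=2-\#\Gamma_0(\bar u)$. So all the even ends of $u$ cover a single end of $\bar u$, which proves (1). In the situation of (2), $\bar u$ is a cylinder, and so is its unbranched cover $u$.
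\end{proof}

\subsection{Planes and cylinders}

\begin{prop}\label{prop: no breaking}
Consider a tree without trivial cylinders which has at most one unmatched negative end. Its total index is at least $1$, and if equality holds then it consists of a single curve.
\end{prop}

\begin{proof}
The curves glue topologically to a disk or an annulus, over which we trivialize $\xi$.

\step{Case 1: no unmatched end.} The total index is $\mu_0-1$, where $\gamma_0$ is the top. We show by induction on the number of curves that $\theta_0\geq1$, with equality only for a single plane. Let $u$ be the root. By induction $\theta_i\geq1$ at its negative ends. If $E(u)=0$, then $k\geq2$ and $\theta_0\geq2$. If $E(u)>0$, then \eqref{eqn: c} gives $\theta_0\geq1$. Equality forces $c(u)=0$ and $\theta_i=1$ for all $i$, and then $k=0$ by Lemma~\ref{lemma: c zero}(1).

\step{Case 2: one unmatched end.} Let $u$ be a curve on the path from the top to that end, and let $\gamma_1$ be its negative end along the path. By Case 1, $\theta_i\geq1$ for $i\geq2$. The total index is the sum of $\mu_0-\mu_1$ over all such $u$. So it suffices to show that $\mu_0-\mu_1\geq1$, with equality only if $k=1$.

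If $E(u)=0$, then $\theta_0\geq\theta_1+1$ and $\mu_0-\mu_1\geq2$. If $E(u)>0$, then
$$\mu_0-\mu_1=2c(u)+2\sum_{i\geq2}(\lceil\theta_i\rceil-1)+\#\{i\in\{0,1\}\mid\gamma_i\text{ is odd}\}.$$
Suppose this is at most $1$. Then $c(u)=0$, the ends $\gamma_2,\dots,\gamma_k$ are even, and one of $\gamma_0,\gamma_1$ is even. If $\gamma_0$ is even, Lemma~\ref{lemma: c zero}(1) shows that $k=1$ and $\gamma_1$ is odd. If $\gamma_0$ is odd, Lemma~\ref{lemma: c zero}(2) shows that $k=1$. In both cases $\mu_0-\mu_1=1$.
\end{proof}

\begin{cor}\label{cor: differential}
The moduli spaces in \eqref{eqn: counts} are finite and regular, and
$$d\gamma=n(\gamma)+\bdry\gamma+(\text{monomials of length}\geq2).$$
If $(\alpha,J)$ is unobstructed, then sending every orbit to zero is an augmentation of $\FA(\alpha)$, whose linearization is $(CC(\alpha),\bdry)$. In particular $\bdry^2=0$.
\end{cor}

\begin{proof}
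By Proposition~\ref{prop: no breaking} the moduli spaces equal their compactifications. A plane or cylinder of index one has exactly one even end. Hence $c(u)=0$ and $u$ is immersed. Wendl's theorem~\cite[Theorem 1]{We} says that an immersed genus zero curve is regular if $\op{ind}(u)>\#\Gamma_0(u)-2$, which is the case here. Now apply (P1) and (P2).
\end{proof}

\section{Hyperbolic contact forms}\label{section: hyperbolic}

\subsection{Covers of trivial cylinders}

Conley-Zehnder indices of hyperbolic orbits are multiplicative. Hence a $q$-fold cover $u$ of a curve $\bar u$ with hyperbolic ends, with total branching $b$, satisfies
\begin{equation}\label{eqn: multiplicative}
\op{ind}(u)=q\op{ind}(\bar u)+b;
\end{equation}
see \cite[Lemma 3.3.2]{BH1}. In particular, a cover of a trivial cylinder with $k$ negative ends has index $k-1$. The covers of index one are pairs of pants, and they are not regular. Fabert~\cite{Fa} showed by an obstruction bundle calculation that covers of trivial cylinders do not contribute to the differential. We need this for Pardon's counts, and derive it from Theorem~\ref{thm: Pardon} by a symmetry argument.

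\begin{lemma}\label{lemma: pants}
Let $\gamma$ be a simple hyperbolic orbit of a nondegenerate form $\alpha$ on a closed $3$-manifold $Y$. If $\gamma^a,\gamma^b,\gamma^{a+b}$ are good, then the coefficient $p(\alpha)$ of $\gamma^a\cdot\gamma^b$ in $d(\gamma^{a+b})$ is zero.
\end{lemma}

\begin{proof}
One of $a,b,a+b$ is even, so $\gamma$ is positive hyperbolic. Choose coordinates $(t,z=x+iy)$ near $\gamma=\{z=0\}$ in which
$$\alpha=f\cdot(dt+x\,dy-y\,dx),\qquad f=1+O(|z|^2).$$
Cutting off the contact Hamiltonian of the rotation gives a contactomorphism $\psi$ of $Y$ which equals $(t,z)\mapsto(t,-z)$ near $\gamma$. Let $\alpha'=\psi^*\alpha$, equipped with the pulled back $j$ and perturbation data. Along $\gamma$ the forms $\alpha,\alpha'$ have the same $2$-jet, and the two complex structures agree. So the asymptotic operators of $\gamma^q$ coincide, and this identifies the orientation lines.

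Under this identification $\psi$ acts on each line by $-1$. Indeed, the line is the orientation line of a Cauchy-Riemann operator over $\C$, asymptotic to the given operator on $\xi|_{\gamma^q}$. The index of this operator is odd, because $\gamma^q$ has even Conley-Zehnder index, and $\psi$ acts on its kernel and cokernel by the scalar $-1$. Three lines are involved, so (P4) gives $p(\alpha')=-p(\alpha)$.

Now fix a small $\varepsilon>0$. Since $f(t,z)-f(t,-z)=O(|z|^3)$, there is a nondegenerate form $\alpha''\geq\alpha,\alpha'$ with the $2$-jet of $(f+\varepsilon|z|^2)(dt+x\,dy-y\,dx)$ along $\gamma$. Join $\alpha''$ to $\alpha$ and to $\alpha'$ by linear interpolation with the same cutoff function, keeping $j_s$ fixed along $\gamma$. For both paths the cylinders $\R\times\gamma^q$ are holomorphic and have the same linearized normal operator. For $q\leq a+b$ and small $\varepsilon$ this operator is invertible, being close to an $\R$-invariant one.

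A curve of zero energy with positive end $\gamma^q$ covers $\R\times\gamma$ near that end, hence everywhere by unique continuation. It has index zero only if it is a cylinder. Thus both maps send $\gamma^q$ to $\gamma^q$ plus terms of smaller total action, with the same sign. Comparing the coefficients of $\gamma^a\cdot\gamma^b$ in $d\Phi(\gamma^{a+b})=\Phi d(\gamma^{a+b})$ gives $p(\alpha)=p(\alpha'')=p(\alpha')$. Hence $p(\alpha)=0$.
\end{proof}

\subsection{The full differential}

Call an orbit $\gamma$ {\em clean} if every curve $u$ in every symplectization tree with top $\gamma$ has the following properties: its ends are hyperbolic, and if $E(u)>0$, then either $\op{ind}(u)\geq2$ or $u$ is regular of index one.

\begin{prop}\label{prop: clean}
If $\gamma$ is a good clean orbit in a closed $3$-manifold, then
\begin{equation}\label{eqn: honest}
d\gamma=\sum_u\op{sgn}(u)\,\gamma_1\cdots\gamma_k.
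\end{equation}
The sum is over the curves $u$ modulo $\R$ with $\op{ind}(u)=1$, $E(u)>0$, good negative ends, and an asymptotic marker at the positive end $\gamma$.
\end{prop}

\begin{proof}
Every curve other than a trivial cylinder has positive index, so a tree of index one is a single curve. The energy is determined by the ends. The moduli spaces of positive energy are regular, and (P2) applies. Those of zero energy contribute nothing, by Lemma~\ref{lemma: pants}.
\end{proof}

Let $\beta$ be an $L$-hyperbolic form on $M$ with a generic $j$. By \eqref{eqn: multiplicative}, its orbits of action $<L$ are clean. The same holds for the pullback to any covering space $M'$, since a curve in $\R\times M'$ projects to a curve with the same linearized operator.

Let $A^L(M',\beta)$ be the free supercommutative algebra on the good contractible orbits in $M'$ of action $<L$. Give it the derivation $d$ defined by \eqref{eqn: honest}, using only curves with contractible ends. If $M'$ is closed, Proposition~\ref{prop: clean} identifies it with a differential subalgebra of the algebra $A$ of $M'$.

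\begin{lemma}\label{lemma: covering}
Let $p:A^L(M',\beta)\to A^L(M,\beta)$ send an orbit to its projection if the latter is good, and to zero otherwise. Then $pd=dp$. If $M'=\wt M$, then $p$ is the quotient by the ideal generated by the elements $x-gx$ with $g\in\pi_1(M)$.
\end{lemma}

\begin{proof}
Let $\gamma'$ project to $\gamma$, with corresponding base points; this identifies their orientation lines. A curve with contractible ends and a marker at $\gamma$ has a unique lift with its marker at the base point of $\gamma'$. This bijection preserves signs, and lifts of good orbits are good. Thus $pd\gamma'=d\gamma$ if $\gamma$ is good. If $\gamma$ is bad, then $pd\gamma'=0$, because rotating the marker reverses signs.

For the last statement, $\pi_1(M)$ permutes the lifts of $\gamma$ transitively. The stabilizer of a lift acts on its orientation line by rotating the marker. This action is nontrivial exactly when $\gamma$ is bad.
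\end{proof}

\section{Confinement of holomorphic curves}\label{section: confinement}

Fix a nondegenerate $\alpha$ and any $j$ on $M$, and lift them and the associated metric to $\wt M$. A pair $(f\alpha,j')$ is {\em $\eta$-close} to $(\alpha,j)$ if $|f-1|_{C^1}+|j'-j|_{C^0}<\eta$. Theorem~\ref{thm: elimination} only controls $J$ in $C^0$, so we need a diameter bound which is stable under such perturbations.

\begin{prop}\label{prop: confinement}
For every $L>0$ there are $\delta(L),\eta(L)>0$ with the following property. Let $K\subset\wt M$ be compact, and let its open $\delta(L)$-neighborhood $U$ be contact embedded in a contact $3$-manifold $Y$. Consider a tree over $Y$ of action $<L$, all of whose pairs $(\alpha_s,j_s)$ are $\eta(L)$-close to $(\alpha,j)$ on $U-K$. If its trace meets $K$, then the trace is contained in $U$.
\end{prop}

\begin{proof}
For small $\eta$, the form $d(e^{s-s_0}\alpha)$ tames $J$ uniformly near $\{s=s_0\}$ over $U-K$. So the monotonicity lemma~\cite{Si} gives $c,\rho_0>0$, depending only on $(\alpha,j)$, such that a curve through the center of a ball of radius $\rho\leq\rho_0$ in $\R\times(U-K)$ has area $\int(e+v)\geq c\rho^2$ in that ball.

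Set $T=256L/c$. The orbits of $\alpha$ in $\wt M$ of action $\leq T+2$ form a locally finite link with finitely many components modulo $\pi_1(M)$. Let $V$ be an invariant closed tubular neighborhood of this link, and let $\delta_0$ bound the diameters of its components. By cocompactness there is $r>0$ such that each $q\notin V$ is the point $(0,0)$ of an embedded flow box
$$B_q\simeq[-1,T+1]\times D^2_r,\qquad R_\alpha=\bdry_t,$$
whose coordinates $(t,z)$ have uniformly bounded derivatives and satisfy $dt=\alpha$ at $q$. Let $\delta_1$ bound the diameters of the boxes. Fix $\rho<\min(\rho_0,1/4)$ so that the $\rho$-ball about $q$ lies in $\{|t|\leq2\rho,\ |z|\leq r/2\}$.

\step{Step 1.} We claim that for some $\hbar>0$ and all small $\eta$ the following holds. If a curve $u$ of the tree passes through $(s_0,q)$, where $q\notin V$ and $B_q\subset U-K$, then the integral $E_q$ of $e$ over $u^{-1}(\R\times B_q)$ is at least $\hbar$.

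Choose $\phi\geq0$ of integral one, supported in $[-4\rho,4\rho]$, with $\phi\geq1/(8\rho)$ on $[-2\rho,2\rho]$. Choose $\phi_1$ of integral one, supported in $[0,T]$, with $0\leq\phi_1\leq2/T$. Let $\kappa$ be the compactly supported primitive of $\phi-\phi_1$. Let $h:D^2_r\to[0,1]$ vanish near the boundary and equal $1$ on $D^2_{r/2}$. Stokes' theorem for the compactly supported form $\kappa(t)h(z)\phi(s-s_0)\,ds$ gives
\begin{equation}\label{eqn: flux}
\int(\phi(t)-\phi_1(t))\,h\,\phi(s-s_0)\,u^*(ds\wedge dt)=\int\kappa\,\phi(s-s_0)\,u^*(dh\wedge ds).
\end{equation}
If a bounded $1$-form $\nu$ annihilates $\bdry_s$ and $R_{\alpha_s}$, then $u^*(ds\wedge\nu)=O(\sqrt{ev})$, since $e$ controls the square of the $\xi$-component of $du$ and $v$ the square of the rest. Also $dt(R_{\alpha_s})=1+O(\eta)$ and $dh(R_{\alpha_s})=O(\eta)$. Hence
$$u^*(ds\wedge dt)=v+O(\eta v+\sqrt{ev}),\qquad u^*(dh\wedge ds)=O(\eta v+\sqrt{ev}).$$
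By \eqref{eqn: energy}, $\int\phi(s-s_0)v\leq L$. Monotonicity, \eqref{eqn: flux} and the Cauchy-Schwarz inequality now give
$$\frac{c\rho^2-E_q}{64\rho^2}\leq\int\phi(t)\,h\,\phi(s-s_0)\,v\leq\frac{2L}{T}+C(\eta+\sqrt{E_q}),$$
where $C$ depends only on $(\alpha,j)$ and $L$. Since $2L/T=c/128$, the claim follows.

\step{Step 2.} Suppose the trace $Z$ meets $K$ and is not contained in $U$. For $0<a<\delta(L)-\delta_0-1$, there is a point of $Z-V$ whose distance from $K$ lies in $[a,a+\delta_0+1]$. Otherwise the closed $a$-neighborhood of $K$, together with the components of $V$ that meet it, would cut out a nonempty proper open and closed subset of $Z$. As $V$ is closed, we can move this point slightly so that it lies on the projection of a curve.

If $\delta(L)$ is large in terms of $L/\hbar$, $\delta_0$ and $\delta_1$, we obtain more than $L/\hbar$ such points whose boxes are disjoint and lie in $U-K$. By Step 1 the total energy of the tree exceeds $L$, a contradiction.
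\end{proof}

\section{A model on the holed sphere}\label{section: model}

\subsection{The contact form}

Give $S^3\subset\C^2$ the form $\alpha_{\op{st}}=\sum_k(x_k\,dy_k-y_k\,dx_k)$, and let $X$ generate the rotation of $z_2$, so that $\alpha_{\op{st}}(X)=1-|z_1|^2$. For $m\geq1$ set
$$B(z)=z\,\frac{2z^{m-1}-1}{2-z^{m-1}},\qquad G=i\,\frac{1+B}{1-B},\qquad\op{Im}G=\frac{1-|B|^2}{|1-B|^2}.$$
The function $B$ is a Blaschke product of degree $m$. It has $m-1$ critical points in the closed disk, counted with multiplicity, all in the interior. They are simple, because $B'(0)\neq0$ and they are permuted by the $(m-1)$st roots of unity. The function $G$ has $m$ simple poles on the unit circle.

View $G=G(z_1)$ as a function on $S^3$ with poles at $m$ points $p_1,\dots,p_m$ of the circle $\{z_2=0\}$. On their complement define
$$\sigma=\frac{\op{Im}G}{1-|z_1|^2}\,\alpha_{\op{st}},\qquad N_R=\{|G|\leq R\}.$$
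The coefficient of $\alpha_{\op{st}}$ is smooth and positive. We always take $R$ so large that it exceeds the moduli of the critical values of $G$, and $N_{R'}$ is the complement of $m$ disjoint open balls for all $R'\geq R$.

\begin{lemma}\label{lemma: model}
Let $\chi:[0,\infty)\to(0,\infty)$ be smooth, nondecreasing, and constant on $[0,R]$. Then $\chi(|G|)\sigma$ has exactly $m-1$ simple orbits. They are hyperbolic of Conley-Zehnder index $2$. In particular, all its orbits have degree $\geq1$, and there are none if $m=1$.
\end{lemma}

\begin{proof}
The form $\sigma'=\chi(|G|)\sigma$ is $X$-invariant, so $i_Xd\sigma'=-d\mu$ for the function $\mu=\sigma'(X)=\chi(|G|)\op{Im}G$. The Reeb flow preserves the fixed circle $\{z_2=0\}$, which carries no orbit since the $p_k$ have been removed. Off this circle, the flow projects to the Hamiltonian flow of $\mu$ on the open $z_1$-disk, for the area form induced by $i_X(\sigma'\wedge d\sigma')$.

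The function $w\mapsto\chi(|w|)\op{Im}w$ has positive derivative in the direction of $\op{Im}w$. So the critical points of $\mu$ are those of $G$. Near them $\mu$ is harmonic, and they are nondegenerate saddles. A nonconstant periodic trajectory in the disk would be a level curve enclosing a local extremum of $\mu$, so there are none. The simple orbits are therefore the circles over the $m-1$ saddles.

These circles are hyperbolic, with rotation number $0$ in the trivialization $dz_1:\xi\to\C$. The global section $(-\bar z_2,\bar z_1)$ of $\xi$ winds $-1$ times in this trivialization. In the global trivialization the rotation number is thus $1$.
\end{proof}

\subsection{Embedding the model}

We use two consequences of geometrization; see \cite{AFW}. First, $\pi_1(M)$ is residually finite. Second, the prime summands of $M$ are covered by $S^3$, $S^2\times\R$ or $\R^3$. Hence, if $\wt M$ is noncompact, it is exhausted by compact holed $3$-spheres, which can be taken to be balls if $M$ is aspherical.

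\begin{lemma}\label{lemma: embedding}
Suppose $\wt M$ is tight and noncompact, and let $K\subset\wt M$ be compact. For some $m$ and $R$ there is a contact embedding $N_{R+4}\subset\wt M$ with $K\subset\op{int}N_R$. If $M$ is aspherical, one can take $m=1$.
\end{lemma}

\begin{proof}
Choose a holed sphere $N$ with $m$ boundary components which contains $K$ in its interior. By Giroux's theory~\cite{Gi} and tightness, we may isotope each boundary sphere so that it has the characteristic foliation of the unit sphere in $(\R^3,\ker(dz+x\,dy-y\,dx))$. Cap off $N$ with copies $D_1,\dots,D_m$ of the unit ball. The contact dilation $(x,y,z)\mapsto(\lambda x,\lambda y,\lambda^2z)$ can be cut off in a slightly larger ball around each $D_k$ which misses $K$.

The resulting $3$-sphere is tight. Indeed, an overtwisted disk could be moved off the centers of the $D_k$ and then pushed into $N$ by the dilations. By Eliashberg~\cite{El} the sphere is standard, and we can arrange that the centers are the points $p_k$. Choose $R$ so that the complement of $\op{int}N_R$ lies in $\bigcup_k\op{int}D_k$. Then use the dilations to shrink each $D_k$ into $S^3-N_{R+4}$. This does not move $K$, and the image of $N$ now contains $N_{R+4}$.
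\end{proof}

If $\wt M$ is tight and compact, it is the standard $S^3$ by \cite{El}. So for universally tight $\xi$, every compact subset of $\wt M$ has a simply connected neighborhood which embeds in the standard $S^3$. In particular $c_1(\xi)$ vanishes on $\pi_2(M)$, and such embeddings preserve the degrees of orbits.

\section{Cycles in the universal cover}\label{section: cover}

In this section $\xi$ is universally tight. For an $L$-hyperbolic form $\beta$ with a generic $j$ we write $\wt A^L(\beta)=A^L(\wt M,\beta)$. An element is {\em supported in $K$} if all the orbits that occur in it lie in $K$.

\subsection{Comparison with the sphere}

\begin{lemma}\label{lemma: comparison}
Fix such a pair $(\beta,j)$ and a compact set $K\subset\wt M$. There is a compact set $K^+\supset K$ with the following property. Embed a neighborhood of $K^+$ in the standard $S^3$, and extend the lift of $(\beta,j)$ from $K^+$ to a pair $(\beta',j')$ on $S^3$ with $\beta'$ nondegenerate. Then the differentials of $A(\beta')$ and $\wt A^L(\beta)$ agree on the orbits of action $<L$ in $K$, and on all the orbits in trees below them.

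Consequently $d^2=0$ on $\wt A^L(\beta)$, and $1$ is not exact there.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop: confinement} with $(\beta,j)$ as the reference pair, and let $K^+=\overline U$. Over both $S^3$ and $\wt M$, the trees in question stay in $U$. So they are the same trees, their orbits are clean, and Proposition~\ref{prop: clean} applies. The last statement follows because any element is supported in some $K$, extensions exist by Fact~\ref{fact: generic}, and $A(\beta')$ has an augmentation.
\end{proof}

\subsection{Uniform primitives}

Fix a reference pair $(\alpha,j)$ as in Section~\ref{section: confinement}. A pair $(\beta,j_\beta)$ on $M$ is {\em $(L,\eta)$-admissible} if $\beta$ is $L$-hyperbolic, $j_\beta$ is generic, and the pair is $\eta$-close to $(\alpha,j)$. We always take $\eta<1/2$, so that $\alpha/2\leq\beta\leq2\alpha$.

\begin{prop}\label{prop: primitives}
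For every compact $K\subset\wt M$ and every $L>0$, there are a compact $K'\supset K$ and numbers $L'\geq L$ and $\eta'>0$ such that the following holds for all $(L',\eta')$-admissible pairs. Let $x\in\wt A^{L'}(\beta)$ be a homogeneous cycle of action $<L$ supported in $K$. Suppose that $x$ has degree $\leq0$ or that $M$ is aspherical. Then
$$x=c+dw,$$
where $c\in\Q$, and $w$ has action $<L'$ and is supported in $K'$.
\end{prop}

\begin{proof}
If $\wt M=S^3$, choose an irrational ellipsoid form $\alpha_2\leq\alpha/2$ and $D$ with $2\alpha\leq D\alpha_2$. The map from $\beta$ to $\alpha_2$ sends $x$ to a constant for degree reasons. So Lemma~\ref{lemma: continuation}(2) applies with $L'=DL$. From now on assume that $\wt M$ is noncompact.

\step{Step 1: the constants.} Let $K^*$ be the closed $\delta(L)$-neighborhood of $K$. By Lemma~\ref{lemma: embedding}, choose $N_{R+4}\subset\wt M$ with $K^*\subset\op{int}N_R$, taking $m=1$ if $M$ is aspherical. Choose $a>0$ with $a\sigma<\alpha/2$ on $N_R$, and set
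$$D=2+2\max_{N_{R+1}}\frac{\alpha}{a\sigma},\qquad L'=DL,\qquad\eta'=\min(\eta(L),\eta(L')).$$
Let $K'$ be the closed $\delta(L')$-neighborhood of $N_{R+4}$. None of these depends on $\beta$.

Let $W=\{R+2\leq|G|\leq R+3\}$ and $\Sigma=\{|G|=R+5/2\}$. Suppose a monotone path is equal to $(C\sigma,j_\beta)$ over $W$, where $C$ is a constant. In the coordinate $s'=s/C$, the structure $J$ is adapted to $\sigma$ over $W$. By \eqref{eqn: energy}, a curve of action $<L'$ has $\sigma$-area at most
$$C^{-1}\int e+C^{-2}\int_{|s-s_0|\leq C}v\leq3L'/C$$
in $\{|s'-s'_0|\leq1\}\times W$. By monotonicity, we can fix $C$ so large that
\begin{itemize}
\item[($*$)] no such curve meets $\R\times\Sigma$.
\end{itemize}
We also require $C\sigma>2\alpha$ on $N_{R+4}$. Choose $\chi$ as in Lemma~\ref{lemma: model}, equal to $a$ on $[0,R]$ and to $C$ on $[R+1/2,\infty)$.

\step{Step 2: three contact forms.} Given an admissible pair, let $(\beta',j')$ be an extension to $S^3$ as in Lemma~\ref{lemma: comparison}, applied with $K'$ and $L'$. All the paths below use $j'$. We construct nondegenerate forms $\alpha_1,\alpha_2$ on this $S^3$ such that
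\begin{enumerate}
\item[(a)] $\alpha_2=\chi(|G|)\sigma$ on $N_{R+3}$, and $\alpha_2=\beta'$ outside $N_{R+4}$;
\item[(b)] $\alpha_1=\beta'$ on $K^*$, and $\alpha_1=\alpha_2$ outside $N_{R+1}$;
\item[(c)] $\beta'\leq\alpha_1$ and $\alpha_2\leq\alpha_1\leq D\alpha_2$.
\end{enumerate}
On $\op{int}N_{R+4}-N_{R+3}$, let $\alpha_2$ interpolate between $C\sigma$ and $\beta'$, and apply Fact~\ref{fact: generic} to this open set. Then $\alpha_2\geq\beta'$ outside $N_{R+1/2}$. To define $\alpha_1$ on $N_{R+1}$, use a partition of unity to combine $\beta'$ near $K^*$, $\alpha_2$ near $\bdry N_{R+1}$, and $\beta'+\alpha_2$ in between. Each of these, where it is used, is at least $\max(\beta',\alpha_2)$ and at most $(D-1)\alpha_2$. Finally apply Fact~\ref{fact: generic} to $\op{int}N_{R+1}-K^*$.

Linear interpolation gives monotone paths, and hence maps
$$A(\beta')\xleftarrow{\ \Phi_1\ }A(\alpha_1)\xrightarrow{\ \Phi_2\ }A(\alpha_2).$$

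\step{Step 3: lifting the cycle.} By Lemma~\ref{lemma: comparison}, $x$ is a cycle in $A(\beta')$. Consider the trees of action $<L$ with top in $K$ that are made of curves for $\alpha_1$, for $\beta'$, and for the path between them. By Proposition~\ref{prop: confinement} they stay over $K^*$, where all three almost complex structures coincide and are $\R$-invariant. The orbits in these trees generate differential subalgebras of $A(\alpha_1)$ and $A(\beta')$. The map $\Phi_1$ between these subalgebras has the triangular form \eqref{eqn: triangular}, so it is an isomorphism whose inverse does not increase action. Hence $x=\Phi_1(x_1)$ for a cycle $x_1$ of action $<L$ supported in $K^*$.

\step{Step 4: a primitive.} By ($*$), $\Phi_2(x_1)$ is supported in $N_{R+5/2}$. By Lemma~\ref{lemma: model} and the assumption on $x$, it is a constant $c$. Lemma~\ref{lemma: continuation}(2) gives $x_1=c+dw_1$ with $w_1\in A(\alpha_1)$ of action $<L'$.

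By ($*$) again, no orbit of $\alpha_1$ of action $<L'$ meets $\Sigma$, and the subalgebra generated by these orbits is a tensor product $A_{\op{in}}\otimes A_{\op{out}}$ of differential algebras. The factors are generated by the orbits inside and outside $N_{R+5/2}$. Let $\epsilon$ be the restriction to $A_{\op{out}}$ of an augmentation of $A(\alpha_1)$, and set $w_2=(\op{id}\otimes\epsilon)(w_1)$. Since $x_1\in A_{\op{in}}$, we have $x_1=c+dw_2$.

Let $w=\Phi_1(w_2)$, so that $x=c+dw$ in $A(\beta')$ and $w$ has action $<L'$. The path from $\alpha_1$ to $\beta'$ is equal to $\beta$ over $K'-N_{R+4}$. So $w$ is supported in $K'$, by Proposition~\ref{prop: confinement} applied to the compact set $N_{R+4}$. By Lemma~\ref{lemma: comparison}, the equation holds in $\wt A^{L'}(\beta)$.
\end{proof}

\section{The definition of $HC(M,\xi)$}\label{section: definition}

\subsection{An equivariant homotopy}

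Let $\Omega=\Q[\tau,d\tau]$ be the algebra of polynomial forms on $[0,1]$, with $d\tau$ in degree $-1$. For $z=z_0(\tau)+d\tau\cdot z_1(\tau)$ in the tensor product of $\Omega$ with a complex, put $\mathcal{I}z=\int_0^\tau z_1$. If $z$ is a cycle, then
\begin{equation}\label{eqn: integration}
z=z_0(0)+d\,\mathcal{I}z.
\end{equation}

\begin{prop}\label{prop: homotopy}
Let $\xi$ be universally tight and let $\alpha$ be $L_0$-hyperbolic. There are $L\geq L_0$, an $L$-hyperbolic form $\beta\leq2\alpha$ with a generic $j_\beta$, and a $\pi_1(M)$-equivariant map of differential graded algebras
$$H:\wt A^{L_0}(\beta)\to\Omega\otimes\wt A^L(\beta)$$
with the following properties. At $\tau=0$ it is the inclusion. Its value $\varphi$ at $\tau=1$ sends every element of degree $\leq0$ to a constant. If $M$ is aspherical, $\varphi$ sends every element to a constant.
\end{prop}

\begin{proof}
Fix any $j$, and take $(\alpha,j)$ as the reference pair. All the constants will be chosen before $\beta$.

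\step{Step 1: the constants.} Let $n_0$ be as in Corollary~\ref{cor: elimination}. Let $K_0$ be the closed $\delta(L_0)$-neighborhood of a compact fundamental domain, and let $\Gamma$ be the finite set of $g\in\pi_1(M)$ with $gK_0\cap K_0\neq\varnothing$. The actions of orbits have a positive lower bound for forms $C^1$-close to $\alpha$. So there are $\eta_0\leq\eta(L_0)$ and $N\geq1$ such that, for $\eta_0$-close pairs, a monomial of action $<L_0$ has at most $N$ factors.

For $i=1,\dots,n_0$, apply Proposition~\ref{prop: primitives} to $\Gamma K_{i-1}$ and $NL_{i-1}$, and set $K_i=\Gamma K'$, $L_i=L'$ and $\eta_i=\eta'$. Put $L=L_{n_0}$. By Corollary~\ref{cor: elimination}, choose an $(L,\min_i\eta_i)$-admissible pair $(\beta,j_\beta)$ with at most $n_0$ orbits of action $<L_0$.

Let $v_1,v_2,\dots$ represent the $\pi_1(M)$-orbits of generators of $\wt A^{L_0}(\beta)$. We choose them to meet the fundamental domain and order them by action. There are at most $n_0$ of them. By Proposition~\ref{prop: confinement}, $v_i$ and $dv_i$ are supported in $K_0$. Hence $dv_i$ is a polynomial in the $gv_k$ with $k<i$ and $g\in\Gamma$, and the stabilizer of the orbit $v_i$ is a finite group contained in $\Gamma$.

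\step{Step 2: the induction.} Call a generator {\em low} if it has degree $\leq0$ or if $M$ is aspherical. We define $H(v_i)$ inductively, so that its coefficients have action $<L_i$ and are supported in $K_i$, and so that $\varphi(v_i)$ is a constant when $v_i$ is low. This constant is zero unless $v_i$ has degree zero.

The cycle $z=H(dv_i)$ is already defined. Set $y=v_i+(\mathcal{I}z)|_{\tau=1}$. By \eqref{eqn: integration},
$$d(v_i+\mathcal{I}z)=z,\qquad dy=\varphi(dv_i).$$
The element $y$ and the coefficients of $\mathcal{I}z$ have action $<NL_{i-1}$ and are supported in $\Gamma K_{i-1}$. If $v_i$ is not low, let $H(v_i)=v_i+\mathcal{I}z$.

If $v_i$ is low, then $dy=0$. Indeed, if $v_i$ has degree $\leq0$, each monomial of $dv_i$ contains a generator of negative degree, which $\varphi$ annihilates. If $M$ is aspherical, then $\varphi(dv_i)$ is an exact constant, which is zero by Lemma~\ref{lemma: comparison}. So Proposition~\ref{prop: primitives} gives $y=c+dw$. The stabilizer of $v_i$ acts on $v_i$, on $z$ and on $y$ through the same sign character. By averaging, we may assume that it also acts on $c$ and $w$ through that character. Define
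$$H(v_i)=v_i+\mathcal{I}z-d(\tau w).$$
Then $dH(v_i)=H(dv_i)$, the values at $\tau=0,1$ are $v_i$ and $c$, and the required bounds hold.

In both cases $H(gv_i)=gH(v_i)$ is well defined, which completes the induction. A monomial of degree $\leq0$ either contains a generator of negative degree or consists of generators of degree zero. So $\varphi$ has the stated properties.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: contractible}}

Denote the given form by $\alpha_0$.

(1) By residual finiteness, an overtwisted disk in $\wt M$ embeds in a finite cover $M'$. The contact homology of an overtwisted manifold vanishes; see \cite{Ya,BvK} and \cite[Section 1.8]{Pa}. Thus $1=dx$ for the pullback of $\alpha_0$ to $M'$, where $x$ has action $<L$ for some $L$. By Theorem~\ref{thm: elimination}, choose an $L$-hyperbolic form $\beta\leq\alpha_0$ on $M$, with a generic $j$. Applying $\Phi$ on $M'$ and dividing by $I$, we see that $1$ is exact in $A^L(M',\beta)$. By Lemma~\ref{lemma: covering} it is exact in $A(\beta)$. By Lemma~\ref{lemma: continuation}, $H(A(\alpha_0))=0$.

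(2) and (3). Given $L_0$, choose an $L_0$-hyperbolic form $\alpha\leq\alpha_0/2$ and apply Proposition~\ref{prop: homotopy}. Then $\beta\leq\alpha_0$, and the quasi-isomorphism $\Phi:A(\alpha_0)\to A(\beta)$ takes elements of action $<L_0$ into $F=A^{L_0}(M,\beta)$. By Lemma~\ref{lemma: covering}, $H$ descends to a map $F\to\Omega\otimes A(\beta)$. It is the inclusion at $\tau=0$; call its value at $\tau=1$ $\bar\varphi$.

Let $x\in A(\alpha_0)$ be a cycle of action $<L_0$, of degree $\leq0$ unless $M$ is aspherical. By \eqref{eqn: integration}, $\Phi(x)$ is homologous to $\bar\varphi(\Phi(x))$, which is a constant. Hence $x$ is homologous to a constant.

Next suppose that $1=dx$, where $x\in A(\alpha_0)$ has degree $1$ and action $<L_0$. Lift $\Phi(x)$ to an element $\wt x\in\wt A^{L_0}(\beta)$ of degree $1$. Then $d\varphi(\wt x)=\varphi(d\wt x)$ is a constant which projects to $\bar\varphi(1)=1$. So $1$ is exact in $\wt A^L(\beta)$, contradicting Lemma~\ref{lemma: comparison}. Since $L_0$ was arbitrary, the theorem follows. \qed

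\subsection{Proof of Theorem~\ref{thm: main}}

Part (1) follows from Corollary~\ref{cor: differential} and Theorem~\ref{thm: contractible}(1), because an unobstructed pair gives an augmentation of $A(\alpha)$.

(2) Write $A=A(\alpha)$ and $P=P(\alpha)$. The augmentations in the statement are the same as the graded augmentations $\epsilon:A\to\Q$. A curve with contractible positive end cannot have exactly one noncontractible negative end. Hence the linearization of $\FA(\alpha)$ at $\epsilon$ is
$$C_\epsilon=\ker\epsilon/(\ker\epsilon)^2\ \oplus\ P\otimes_A\Q_\epsilon.$$
Ordering the generators by action shows that $P$ is a semifree $A$-module, and that $A$ is cofibrant in the model category of $\Z$-graded commutative differential algebras over $\Q$. We use three standard facts; see \cite{Hi}, and \cite{Ch} for their use in contact homology.
\begin{itemize}
\item A quasi-isomorphism between cofibrant algebras has a homotopy inverse.
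\item If it respects given augmentations, it induces a quasi-isomorphism on $\ker\epsilon/(\ker\epsilon)^2$.
\item The groups $H(P\otimes_A\Q_\epsilon)=\op{Tor}^A(P,\Q_\epsilon)$ are invariant under compatible quasi-isomorphisms of algebras and modules.
\end{itemize}

By Theorem~\ref{thm: contractible}(2), adjoining generators degree by degree produces a quasi-isomorphism $B\to A$, where $B$ is cofibrant and generated in degrees $\geq1$. The algebra $B$ has exactly one graded augmentation $\epsilon_B$. Composing it with a homotopy inverse gives an augmentation of $A$. Every graded augmentation $\epsilon$ of $A$ pulls back to $\epsilon_B$. Therefore
$$H(C_\epsilon)\simeq H\big(\ker\epsilon_B/(\ker\epsilon_B)^2\big)\oplus\op{Tor}^B(P,\Q)$$
is independent of $\epsilon$.

If $\alpha'\geq\alpha$, then by Lemma~\ref{lemma: continuation} and the facts above, $\Phi$ induces a quasi-isomorphism $C_{\epsilon\circ\Phi}\to C_\epsilon$. Any two forms have a common nondegenerate upper bound. So
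$$HC(M,\xi):=H(C_\epsilon)$$
is independent of all choices up to isomorphism. All the maps used respect parity and free homotopy classes. For an unobstructed pair, Corollary~\ref{cor: differential} identifies $(CC(\alpha),\bdry)$ with one of the complexes $C_\epsilon$.

(3) By Theorem~\ref{thm: contractible}(3) we can take $B=\Q$. Then the first summand of $C_\epsilon$ is acyclic, and the projection $P\to P\otimes_A\Q_\epsilon$ is a quasi-isomorphism. This identifies $H(C_\epsilon)$ canonically with $H(P(\alpha))$. Given two sets of choices with forms $\alpha_1,\alpha_2$, choose a nondegenerate $\alpha'\geq\alpha_1,\alpha_2$ and define $\Phi_{\mathcal{D}_2\mathcal{D}_1}$ by the isomorphisms
$$H(P(\alpha_1))\xleftarrow{\ \sim\ }H(P(\alpha'))\xrightarrow{\ \sim\ }H(P(\alpha_2)).$$
By Lemma~\ref{lemma: continuation}(1), this does not depend on $\alpha'$ or on the paths, and it satisfies the composition law. \qed

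\end{document}
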